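\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Khintchine's theorem and inhomogeneous transference\\
on differentiable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Beresnevich \& Velani proved that an extremal differentiable
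submanifold of $\R^n$ is simultaneously inhomogeneously extremal. We
determine exactly how much smoothness is needed for this transference
to hold at the level of Khintchine's theorem. If a $C^1$ manifold of
dimension $d\ge3$ satisfies the convergence half of Khintchine's
theorem, then it satisfies both halves of the inhomogeneous theorem,
for every shift. For $C^1$ curves and surfaces this is false, even if
the whole homogeneous theorem is assumed. In general, transference
holds for all $d$-dimensional manifolds whose tangent planes have
modulus of continuity $\omega$ if and only if
$\sum_t(\omega(2^{-t})/\sqrt t\,)^d$ converges.
\end{abstract}

\section{Introduction}

Metric Diophantine approximation on manifolds asks which properties of
a typical point of $\R^n$ are shared by a typical point of a
submanifold. The subject grew out of Mahler's problem on the Veronese
curves and Sprindzuk's conjecture on non-degenerate manifolds, which
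was proved by Kleinbock \& Margulis \cite{KM}. Both concern exponents
of approximation. Our interest is in the finer benchmark set by
Khintchine's theorem.

An \emph{approximating function} is a non-increasing function
$\psi:[1,\infty)\to(0,\infty)$. For $\theta\in\R^n$ let
$$
\cS(\psi,\theta):=\{y\in\R^n:\|qy-\theta\|<\psi(q)
\text{ for infinitely many }q\in\N\},\qquad \cS(\psi):=\cS(\psi,0).
$$
Here $\|\cdot\|$ is the distance to $\Z^n$ in the supremum norm
$|\cdot|$. Throughout, $\cM$ is a differentiable (that is, $C^1$)
submanifold of $\R^n$ of dimension $1\le d<n$, and $\mu$ is the induced
Lebesgue measure on $\cM$. The manifold is \emph{extremal} if
$\mu(\cS(q^{-w}))=0$ for all $w>1/n$. It is \emph{simultaneously
inhomogeneously extremal} (SIE) if, for every $\theta$, the set
$\cS(q^{-w},\theta)$ is $\mu$-null for $w>1/n$ and $\mu$-full for
$w<1/n$. The following transference principle is the main result of
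\cite{BV1}.

\bigskip
\noindent\textbf{Theorem A (Beresnevich \& Velani) }
{\it A differentiable submanifold of $\R^n$ is extremal if and only if
it is SIE.}
\bigskip

Theorem A has been extended to contracting measures and systems of
linear forms \cite{BV2}, to non-extremal manifolds \cite{GM} and to
weighted approximation \cite{CGGMS}. These are again statements about
exponents. The underlying argument gives away a factor $q^{\epsilon}$
in the approximating function, and so it cannot detect the dichotomy
\begin{equation}\label{e:K}
\mu(\cS(\psi,\theta))=
\begin{cases}
0&\text{if }\sum_q\psi(q)^n<\infty,\\
\text{full}&\text{if }\sum_q\psi(q)^n=\infty.
\end{cases}
\end{equation}
We say that $\cM$ is of \emph{inhomogeneous Khintchine type} if
\eqref{e:K} holds for all $\psi$ and all $\theta$. It is of
\emph{Khintchine type} if \eqref{e:K} holds for all $\psi$ and
$\theta=0$, and of \emph{Khintchine type for convergence} if the first
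line of \eqref{e:K} does. For non-degenerate manifolds, in the sense of
\cite{KM}, the theory was completed in \cite{BY} and \cite{BD},
following \cite{Ber}.

\bigskip
\noindent\textbf{Theorem B (Beresnevich \& Yang, Beresnevich \& Datta) }
{\it Let $\cM$ be non-degenerate. Then $(a)$ $\cM$ is of Khintchine
type for convergence, and moreover $(b)$ $\cM$ is of inhomogeneous
Khintchine type.}
\bigskip

Huang \cite{Huang} has proved Khintchine type theorems for affine
subspaces under Diophantine conditions. In each of these works the
curvature or the arithmetic of $\cM$ is used to count rational points
near it. Theorem A uses neither, which suggests the following question:
\emph{is every differentiable manifold of Khintchine type also of
inhomogeneous Khintchine type?} The answer turns out to depend on the
dimension.

\begin{theorem}\label{t1}
Let $\cM$ be a differentiable submanifold of $\R^n$ of dimension
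$d\ge3$. Then
$$
\cM\text{ is of Khintchine type for convergence}\iff
\cM\text{ is of inhomogeneous Khintchine type}.
$$
\end{theorem}

For curves and surfaces the answer is negative, and we can say exactly
how much extra smoothness is required. A \emph{modulus of continuity}
is a concave non-decreasing function $\omega:(0,\infty)\to(0,\infty)$
with $\omega(0+)=0$. We say that $\cM$ is of class $C^{1,\omega}$ if
locally, after permuting the coordinates, it is the graph of a map $f$
with $|Df(x)-Df(y)|\ll\omega(|x-y|)$.

\begin{theorem}\label{t2}
Let $1\le d<n$, let $\omega$ be a modulus of continuity and consider
the series
\begin{equation}\label{e:series}
\sum_{t=1}^\infty\Big(\frac{\omega(2^{-t})}{\sqrt t}\Big)^d .
\end{equation}

$(a)$ If \eqref{e:series} converges, then every $d$-dimensional
$C^{1,\omega}$ submanifold of $\R^n$ that is of Khintchine type for
convergence is of inhomogeneous Khintchine type.

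$(b)$ If \eqref{e:series} diverges, then there is a $d$-dimensional
$C^{1,\omega}$ submanifold of $\R^n$ that is of Khintchine type, but on
which $\mu(\cS(\psi,\theta))>0$ for some $\theta$ and some
approximating function with $\sum\psi(q)^n<\infty$.
\end{theorem}

Every $C^1$ manifold is locally $C^{1,\omega}$ for some $\omega$, and
\eqref{e:series} always converges when $d\ge3$. Thus Theorem~\ref{t1}
is a case of Theorem~\ref{t2}(a). For curves with
$\omega(r)\asymp(\log\frac1r)^{-\alpha}$, and for surfaces with
$\omega(r)\asymp(\log\log\frac1r)^{-\alpha}$, transference holds
precisely when $\alpha>\frac12$. Since a non-degenerate manifold is
$C^2$ near almost every point, we also see that part (b) of Theorem B
follows from part (a).

The convergence half of Theorem~\ref{t2}(a) comes from a statement
about a single function, with no Diophantine hypothesis on $\cM$. Call
$\psi$ \emph{regular} if $q^{2c}\psi(q)$ is non-increasing for some
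$c>0$.

\begin{theorem}\label{t3}
Let $\cM$ be of class $C^{1,\omega}$, let $\psi$ be regular and let
$\ve\le1$ be an approximating function with
$$
\sum_{t=1}^\infty\Big(\frac{\ve(2^t)\,\omega(2^{-t})}{\sqrt t}\Big)^d<\infty .
$$
Then $\mu\big(\cS(\ve\psi,\theta)\setminus\cS(\psi)\big)=0$ for every
$\theta\in\R^n$.
\end{theorem}

\begin{corollary}\label{c1}
On any differentiable manifold, the conclusion of Theorem~\ref{t3}
holds with $\ve=1$ if $d\ge3$. For every $\alpha>\frac12$ it holds with
$\ve(q)=(\log\log q)^{-\alpha}$ if $d=2$, and with
$\ve(q)=(\log q)^{-\alpha}$ if $d=1$ (for large $q$).
\end{corollary}

So the loss of $q^\epsilon$ in \cite{BV1} is reduced in every
dimension. We have not removed the regularity of $\psi$ from
Theorem~\ref{t3}. Theorems~\ref{t1} and~\ref{t2} carry no such
restriction.

\medskip
\noindent\emph{Remark. } The proofs of the positive results apply to
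any measurable subset of $\cM$. Hence Theorem~\ref{t1} is valid for
countably $d$-rectifiable sets, with $d$-dimensional Hausdorff measure.
\medskip

As in \cite{BV1}, the starting point is that the difference of two
inhomogeneous approximations is a homogeneous one. We subtract
approximations to two \emph{different} points of $\cM$, and obtain a
rational point near the line through them. Near this rational point
either $\cM\setminus\cS(\psi)$ has a hole, or $\cM$ has bent away from
the line. The holes have finite total volume, and the bending is
limited by a square function estimate of the kind due to Dorronsoro
\cite{Dor} and Jones \cite{Jones}. The main task is to show that no
hole or bend is used too often. Holes around rational points have been
used to study badly approximable points on manifolds in
\cite{BDGW,KW}. The convex bodies in \S\ref{s:div} and \S\ref{s:ex},
and the duality argument applied to them, are of the type found in
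\cite{BLVV,BY,BD}.

\section{Affine approximation and rational points}\label{s:tools}

\subsection{Reduction of the problem}

Put $m=n-d$, and write $p=(p',p'')\in\R^d\times\R^m$ for $p\in\R^n$.
The Lebesgue measure of a set $E$ is written $|E|$. We may assume that
$\omega\le1$, and we put $\omega_t=\omega(2^{-t})$.

Theorems~\ref{t2}(a) and~\ref{t3} are local, and are unaffected by
integer translations and permutations of the coordinates. So in
\S\S\ref{s:tools}--\ref{s:div} we take $\cM$ to be a measurable subset
of $\ff([0,1)^d)$, where $\ff(x)=(x,f(x))$, the map $f:\R^d\to\R^m$ has
compact support, and $|Df(x)-Df(y)|\ll\omega(|x-y|)$.

\begin{lemma}\label{l:reg}
If $\sum\psi(q)^n<\infty$, then $\psi\le\phi$ for a function $\phi$
that is regular with $c=1/(4n)$ and has $\sum\phi(q)^n<\infty$.
\end{lemma}

\begin{proof}
Let $\phi(q)=\sup_{y\ge q}\psi(y)(y/q)^{1/(2n)}$. Then
$2^t\phi(2^t)^n\ll\sum_{u\ge t}2^{(t-u)/2}\,2^u\psi(2^u)^n$, which is
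summable over $t$.
\end{proof}

By Lemma~\ref{l:reg}, Theorem~\ref{t3} with $\ve=1$ gives the
convergence half of Theorem~\ref{t2}(a). The other half is the
following statement.

\bigskip
\noindent\textbf{Theorem \ref{t2}* }
{\it Suppose that \eqref{e:series} converges and that $\cM$ is of
Khintchine type for convergence. If $\sum\psi(q)^n=\infty$, then
$\cS(\psi,\theta)$ is $\mu$-full for every $\theta\in\R^n$.}
\bigskip

We shall use three classical facts. For a symmetric convex body
$\cC\subset\R^{n+1}$, let $\cov(\cC)$ be the least $\rho$ such that
every translate of $\rho\,\cC$ contains an integer point. The first two
facts follow from Minkowski's second theorem and Mahler's duality
theorem \cite[Chapters VIII and XI]{Cassels}, with constants depending
only on $n$. The third is the Abel--Dini theorem.
\begin{itemize}
\item[(F1)] If $s\,\cC$ contains no non-zero integer point, then
$\cov(\cC)\ll(s^n\vol\cC)^{-1}$.
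\item[(F2)] Some non-zero integer linear form is $O(1/\cov(\cC))$ on
$\cC$.
\item[(F3)] If $\kappa_t\ge0$ and $\sum\kappa_t=\infty$, then
$\sum_t\kappa_t(1+\kappa_1+\dots+\kappa_t)^{-\alpha}$ converges if and
only if $\alpha>1$.
\end{itemize}

\subsection{Marked cubes}

Dyadic cubes in $\R^d$ are half-open. For such a cube $I$ let $\ell(I)$
be its side, $I^{(l)}$ its ancestor of side $2^l\ell(I)$, and $kI$ the
closed concentric cube of side $k\ell(I)$. Let $A_I$ be the best affine
approximation to $f$ in $L^2(I)$, and put
$$
h(I)^2:=\inf_{A\text{ affine}}\ \ell(I)^{-d}\int_{15I}|f-A|^2 .
$$
Since $f$ is Lipschitz, $h(I)\ll\ell(I)$, the derivative $DA_I$ is
bounded, and $|f-A_I|\ll\ell(I)$ on $I$. If $J\subset15I$ is dyadic of
side $\ell(I)$ or $\ell(I)/2$, then comparing $A_I$ and $A_J$ with the
minimising $A$ gives
\begin{equation}\label{e:AA}
|A_I-A_J|\ll h(I)\quad\text{on }15I .
\end{equation}
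The next lemma is a version of the $L^2$ case of Dorronsoro's theorem.

\begin{lemma}\label{l:energy}
Let $e_t=\sum_{\ell(I)=2^{-t}}h(I)^2\ell(I)^{d-2}$. Then
$\sum_{t\ge u}e_t\ll\omega_u^2$ for all $u\ge0$.
\end{lemma}

\begin{proof}
Let $f_t$ be the part of $f$ with frequencies $|\xi|\le2^t$.
Poincar\'e's inequality, applied to $f_t$ on the cubes $15I$, gives
$e_t\ll4^t\int|f-f_t|^2+4^{-t}\int|D^2f_t|^2$. By Plancherel's theorem,
$$
\sum_{t\ge u}e_t\ll\int|\xi|^2|\hat f(\xi)|^2\min\{1,4^{-u}|\xi|^2\}\,d\xi
\ll\sup_{|z|\le2^{-u}}\int|Df(x+z)-Df(x)|^2dx\ll\omega_u^2 .
$$
\end{proof}

Fix a non-empty compact set $E\subset[0,1)^d$. Let $\cD$ be the family
of dyadic cubes of side at most $1$ in $[-7,8)^d$. For each precision
$a$ we mark the cubes at which $f$ bends or $E$ has a hole. This is the
only place where the series conditions are used.

\begin{lemma}\label{l:mark}
Let $(\eta_u)_{u\ge0}$ be positive and non-increasing, with
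$\sum_{u\ge1}(\eta_u\omega_u/\sqrt u)^d<\infty$. For $a=2^{-u}$,
$u=0,1,\dots$, there are finite families $\cB(a)\subset\cD$ of
\emph{marked} cubes such that:
\begin{itemize}
\item[\rm(i)] every cube of side $1$ in $\cD$ is marked;
\item[\rm(ii)] if $I,I^{(1)},\dots,I^{(l)}\in\cD$ are unmarked, then
$h(I)+\dots+h(I^{(l)})\ll a$;
\item[\rm(iii)] every $y\in[-7,8)^d$ with $\dist(y,E)\ge a$ lies in a
marked cube of side at most $\dist(y,E)$;
\item[\rm(iv)] $\sum_u(\eta_u2^{-u})^d\,\#\cB(2^{-u})<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Properties (i)--(iii) survive further marking, so they can be arranged
separately. Mark the unit cubes. Call $I\in\cD$ a Whitney cube if
$\ell(I)\le\dist(I,E)\le4\ell(I)$, and mark the Whitney cubes of side
at least $a/4$. This gives (iii), since the cube containing $y$ with
$\frac14\dist(y,E)<\ell(I)\le\frac12\dist(y,E)$ is a Whitney cube when
$\dist(y,E)<1$. A point lies in at most three Whitney cubes, so their
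total volume is finite. Each contributes $O(\ell(I)^d)$ to the sum in
(iv).

We turn to (ii). Cubes of side at most $a$ contribute $O(a)$ to any
chain. For boundedly many $u$ we may mark all larger cubes, so assume
that $u$ is large. Write $\ell=\ell(I)$ and $h=h(I)$.

\smallskip
\emph{The case $d\ge3$.} Mark $I$ if $\ell>a$ and $h>a(a/\ell)^{1/2}$.
Then (ii) holds by summing a geometric series. Such a cube has
$a^3<h^2\ell$, and hence $a^d\le h^2\ell^{d-2}$. So the contribution to
(iv) is $\ll\sum_te_t<\infty$.

\smallskip
\emph{The case $d=2$.} Mark all cubes with $\ell\ge ua$. Their number
is $\ll(ua)^{-2}$, which is acceptable in (iv). Call $I$ \emph{heavy}
if $a<\ell<ua$ and $h>a/\log u$. The other cubes in this range of sizes
contribute $O(a)$ to any chain. Go through this range in increasing
order of size, and mark $I$ if it is the top of a chain of so far
unmarked cubes whose heavy members have $\sum h>a$. Then (ii) holds.

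The chains that cause different cubes to be marked are disjoint. So at
most $a^{-1}\sum_{I\text{ heavy}}h(I)$ cubes are marked in this way. If
a cube of side $2^{-t}$ is heavy, then $t<u<t+\log_2u$ and
$a\ll h\log(t+2)$. Summing first over $a$, we find that the
contribution to (iv) is
$$
\ll\sum_t\eta_t^2e_t\log(t+2)\ll\sum_u\frac{\eta_u^2}{u+1}\sum_{t\ge u}e_t
\ll\sum_u\frac{\eta_u^2\omega_u^2}{u+1}<\infty .
$$

\emph{The case $d=1$.} Let $U$ be the power of $2$ with $U\le u<2U$,
and put $L=\min\{U^2,\sqrt U/\omega_{U/2}\}$. Mark the $O(1/(La))$
cubes with $\ell\ge La$. Also mark those with $a<\ell<La$ and
$h>a(\ell/(La))^{1/4}$. Then (ii) holds. A cube of the second kind has
$\ell\le2^{-U/2}$ and $a<L(h^2/\ell)(\ell/(La))^{1/2}$. So for the
cubes marked here,
$$
\sum_{U\le u<2U}2^{-u}\,\#\{\text{marked cubes}\}
\ll\frac UL+L\sum_{t\ge U/2}e_t\ll\frac1U+\sqrt U\,\omega_{U/2}.
$$
After multiplication by $\eta_U$ this is summable over the powers of
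$2$, by Cauchy condensation.
\end{proof}

For general $a\in(0,1]$ put $\cB(a)=\cB(2^{-u})$, where
$2^{-u}\le a<2^{1-u}$. Properties (i)--(iii) remain true. Telescoping
\eqref{e:AA} along the cubes that contain a point $y\in I$, we obtain
\begin{equation}\label{e:tele}
|f(y)-A_I(y)|\ll a\quad\text{if $I\in\cD$ and no $J\in\cB(a)$ has
$y\in J\subset I$.}
\end{equation}

\subsection{Auxiliary lemmas}

In this subsection $I$ and $K$ are dyadic subcubes of $[0,1)^d$.

\begin{lemma}\label{l:flat}
Suppose that $K\notin\cB(a)$ meets $E$, and that $y\in13K$ lies in no
cube of $\cB(a)$ contained in $27K$. Then $\dist(y,E)<a$ and
$|f(y)-A_K(y)|\ll a$.
\end{lemma}

\begin{proof}
We have $\dist(y,E)\le7\ell(K)$, and every cube of side at most
$7\ell(K)$ containing $y$ lies in $27K$. So (iii) gives the first
claim. For the second, apply \eqref{e:tele} to the cube $J\ni y$ of
side $\ell(K)$, and use $|A_J(y)-A_K(y)|\ll h(K)\ll a$.
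\end{proof}

For $v=(q,p)\in\R\times\R^n$ define the linear map
$$
\Delta_I(v):=p''-qA_I(0)-(DA_I)p' .
$$
If $q\ne0$, this equals $q\,(p''/q-A_I(p'/q))$. By \eqref{e:AA},
\begin{equation}\label{e:step}
|\Delta_{I^{(1)}}(v)-\Delta_I(v)|\ll
h(I^{(1)})\Big(|q|+\frac{|p'-qx|}{\ell(I)}\Big)\qquad\text{for all }x\in I .
\end{equation}
Given $c,r>0$, we write
$$
a_l:=2^{(1+c)l}r\qquad(l=0,1,\dots).
$$
In the next two lemmas $Q\ge1$ and $a_i\le1$. The constants do not
depend on $Q$, $r$ or $i$.

\begin{lemma}\label{l:up}
Let $x\in I$, and suppose that $I^{(l)}\notin\cB(a_l)$ for
$0\le l\le i$. Let $v$ satisfy
$$
2^{-i-1}Q<q\le2^{-i}Q,\qquad|p'-qx|\le3Q\ell(I),\qquad|\Delta_I(v)|\ll Qr .
$$
Then $K=I^{(i)}$ lies in $[0,1)^d$, and $p'/q\in13K$ and
$|\Delta_K(v)|\ll qa_i$.
\end{lemma}

\begin{proof}
The first claim follows from (i), and the second from
$|p'/q-x|\le6\ell(K)$. By \eqref{e:step} and (ii), passing from
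$I^{(l-1)}$ to $I^{(l)}$ changes $\Delta(v)$ by
$O(a_l2^{-l}Q)=O(2^{cl}Qr)$. Hence $|\Delta_K(v)|\ll2^{ci}Qr\ll qa_i$.
\end{proof}

Let $\phi$ be regular with exponent $c$. A point outside $\cS(\phi)$ is
not rational. Therefore $\{x\in[0,1)^d:\ff(x)\notin\cS(\phi)\}$ is a
countable union of compact sets $E$, each of which satisfies
\begin{equation}\label{e:E}
\|q\ff(x)\|\ge c_0\phi(q)\qquad\text{for all }x\in E,\ q\in\N
\end{equation}
with some $c_0>0$. For such a set, a rational point close to an
approximating plane forces a marked cube.

\begin{lemma}\label{l:force}
Assume \eqref{e:E}. For every $C>0$ there is an $i_0\ge1$ with the
following property. Let $Qr\le\phi(Q)$ and $i\ge i_0$, and suppose that
$K\notin\cB(a_i)$ meets $E$. If $v\in\Z^{n+1}$ satisfies
$$
0<q\le2^{1-i}Q,\qquad p'/q\in13K,\qquad|\Delta_K(v)|\le Cqa_i ,
$$
then $p'/q$ lies in a cube of $\cB(a_i)$ contained in $27K$.
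\end{lemma}

\begin{proof}
If not, Lemma~\ref{l:flat} gives $x\in E$ with
$|q\ff(x)-p|\ll qa_i\ll2^{ci}Qr$. On the other hand,
$\phi(q)\ge(Q/q)^{2c}\phi(Q)\gg2^{2ci}Qr$. For large $i$ this
contradicts \eqref{e:E}.
\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s:conv}

Let $E$ satisfy \eqref{e:E} with $\phi=\psi$. Apply Lemma~\ref{l:mark}
with $\eta_u=\ve(2^{u/3})$, which is permissible because $\ve$ and
$\omega$ are monotonic. For large $t$ put
$$
Q=2^t,\qquad\delta=\psi(Q),\qquad r=\delta/Q .
$$
Then $a_l\le Q^c\psi(Q)\le1$ for $l\le t$. Let $E_t$ be the set of
$x\in E$ with $\|q\ff(x)-\theta\|<\ve(Q)\delta$ for some
$q\in[Q,2Q)$. By the Borel--Cantelli lemma it suffices to show that
$\sum|E_t|<\infty$. The first $d$ coordinates give
$|E_t|\ll Q\delta^d$, so we need only consider those $t$ for which
$\delta\ge Q^{-2}$.

\subsection{Pairing the inhomogeneous points}

Fix a large constant $i_0$, and split $[Q,2Q)$ into intervals of length
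$2^{-i_0}Q$. Take one of them. Let $W$ be the set of
$w=(q_w,p_w)\in\Z^{n+1}$, with $q_w$ in this interval, for which we can
choose a point $x_w\in E$ with
$$
|q_w\ff(x_w)-p_w-\theta|<\delta .
$$
We shall prove that
\begin{equation}\label{e:count}
\#W\ll Q^d+\sum_{l=0}^t(l+1)2^{ld}\,\#\cB(a_l).
\end{equation}
The implied constants in the proof do not depend on $i_0$.

The shift disappears from the difference $v=(q,p)=w-\tilde w$ of two
elements of $W$:
\begin{equation}\label{e:diff}
|p-q_w\ff(x_w)+q_{\tilde w}\ff(x_{\tilde w})|<2\delta .
\end{equation}
In particular, for every cube $K$,
\begin{equation}\label{e:diff2}
|\Delta_K(v)|\ll Q\big(r+|f(x_w)-A_K(x_w)|+|f(x_{\tilde w})-A_K(x_{\tilde w})|\big).
\end{equation}
The points $x_w$ are $2r$-separated. Indeed, otherwise \eqref{e:diff}
gives a non-zero $v$ with $|q|\le2^{-i_0}Q$ and
$|q\ff(x_w)-p|\ll\delta$. Here $q\ne0$ because $\delta$ is small. Since
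$\psi(|q|)\ge2^{2ci_0}\delta$, this contradicts \eqref{e:E} when $i_0$
is large.

Now go through the dyadic subcubes of $[0,1)^d$ in increasing order of
size, starting below side $r$. In each cube, pair off the points $x_w$
that are still unpaired until at most one is left. Call this cube the
\emph{host} of these pairs and of their points. At most one point is
never paired. Each child of a cube passes at most one point up to it,
so
\begin{equation}\label{e:P}
\text{a dyadic cube $K$ contains at most $2^d$ points whose hosts have
side $\ge\ell(K)$.}
\end{equation}
Order each pair $(w,\tilde w)$ so that $v=w-\tilde w$ has $q\ge0$. If
$I$ is its host, then $\ell(I)\ge2r$, and \eqref{e:diff} gives
\begin{equation}\label{e:tang}
|p'-qx_w|\le3Q\ell(I).
\end{equation}
If $q=0$, then $1\le|p|\ll Q\ell(I)$ by \eqref{e:diff}. By \eqref{e:P}
there are $O(Q^d)$ such pairs. Every other pair has a \emph{class} $i$,
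with $i_0\le i\le t$, defined by $2^{-i-1}Q<q\le2^{-i}Q$.

\subsection{The exceptional and ordinary pairs}

A pair of class $i$ with host $I$ is \emph{exceptional} if one of its
points lies in a cube of $\cB(r)$ contained in $I$, or if
$I^{(l)}\in\cB(a_l)$ for some $l\le i$. Otherwise it is
\emph{ordinary}. By \eqref{e:P}, the number of exceptional pairs is
$\ll\sum_{l\le t}2^{ld}\,\#\cB(a_l)$. So \eqref{e:count} will follow
from the next lemma.

\begin{lemma}\label{l:ord}
There are $O(i\,2^{id}\,\#\cB(a_i))$ ordinary pairs of class $i$.
\end{lemma}

\begin{proof}
In this proof `marked' refers to $\cB(a_i)$, and $Z$ is the set of
vertices of the marked cubes. To an ordinary pair with host $I$ attach
the cube $K=I^{(i)}$. By \eqref{e:tele} and \eqref{e:diff2} we have
$|\Delta_I(v)|\ll Qr$. In view of \eqref{e:tang}, Lemmas~\ref{l:up}
and~\ref{l:force} give
\begin{equation}\label{e:ord}
p'/q\in13K,\qquad|\Delta_K(v)|\ll qa_i,\qquad Z\cap27K\ne\emptyset .
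\end{equation}

\emph{Step 1: branching cubes.} Call a dyadic cube $J\subset[0,1)^d$
\emph{branching} if $Z\cap40J$ has diameter at least $\ell(J)$. Every
marked subcube of $[0,1)^d$ is branching, including $[0,1)^d$ itself.

There are $O(\#Z)$ branching cubes. To see this, choose sets
$Z_{-6}\subset Z_{-5}\subset\cdots$ such that $Z_k$ is a maximal
$2^{-k}$-separated subset of $Z$. If $J$ is branching of side $2^{-k}$,
then $41J$ contains two points of $Z_{k+1}$, and at most one of them is
in $Z_{k-6}$. So there are $O(\#Z_{k+1}-\#Z_{k-6})$ such cubes, and the
sum over $k$ telescopes. In particular, only $O(2^{id}\#Z)$ pairs have
a branching $K$.

For any other pair, let $S\supset K$ be the largest dyadic cube such
that no cube in the chain from $K$ to $S$ is branching. The parent of
$S$ is branching, so there are $O(\#Z)$ possibilities for $S$. We fix
$S$ and show that it arises from $O(i2^{id})$ pairs.

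\smallskip
\emph{Step 2: the geometry of $S$.} Suppose that
$K\subset J\subsetneq S$. The set $Z\cap40J^{(1)}$ meets $27K$ and has
diameter less than $2\ell(J)$, so it lies in $40J$. By induction,
$Z\cap40S=Z\cap40K$. This set has diameter less than $\ell(K)$ and lies
in $29K$. Fix a point $z$ of it.

Among the pairs that give $S$, choose one whose cube $K_*$ is smallest.
Let $v_*=(q_*,p_*)$ be its difference, and put $\rho=\ell(K_*)\ge2r$.
Then
\begin{equation}\label{e:ring}
\text{every marked cube contained in $27S$ lies within distance $\rho$
of $z$.}
\end{equation}
The cubes from $K_*$ to $S$ are unmarked. So \eqref{e:step},
\eqref{e:ord} and (ii) give
\begin{equation}\label{e:vstar}
|\Delta_S(v_*)|\ll q_*a_i,\qquad|p_*'/q_*-z|\le21\rho .
\end{equation}

Every pair that gives $S$ has $\ell(I)\ge2^{-i}\rho$ and
$|x_w-z|\le15\cdot2^i\ell(I)\le15\ell(S)$. By \eqref{e:P}, only
$O(2^{id})$ of these pairs have $|x_w-z|<100\rho$, and only $O(2^{id})$
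have $|x_w-z|$ in any one range $[R,2R)$. Let $k=C'i$, where $C'$ is a
large integer constant. If the number of pairs exceeds a sufficiently
large multiple of $i2^{id}$, then there are $w_0,\dots,w_k\in W$ whose
distances $\rho_j=|x_{w_j}-z|$ satisfy
$$
\rho_0\ge100\rho,\qquad\rho_j\ge10\rho_{j-1},\qquad\rho_k\le2^{-i-5}\ell(S).
$$
We show that this is impossible.

\smallskip
\emph{Step 3: a new rational point.} Since $\rho\le\ell(S)/100$, the
ball of radius $\ell(S)$ about $z$ lies in $13S$. By \eqref{e:ring} and
Lemma~\ref{l:flat}, we have $|f-A_S|\ll a_i$ at each $x_{w_j}$. Put
$u_j=w_j-w_0$ for $1\le j\le k$, and $Y(q,p)=p'-qz$. By \eqref{e:diff}
and \eqref{e:diff2},
$$
\tfrac12Q\rho_j\le|Y(u_j)|\le3Q\rho_j,\qquad|\Delta_S(u_j)|\ll Qa_i .
$$
Consider the $2^k$ subset sums of the $u_j$. Their values of
$(q,\Delta_S)$ lie in $O((k2^i)^{m+1})$ boxes with sides $q_*/2$ and
$q_*a_i$. If $C'$ is large, two of them lie in the same box. Their
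difference $u$ is a non-trivial combination of the $u_j$ with
coefficients $0,\pm1$. Because the $\rho_j$ are lacunary,
$$
160Q\rho\le\tfrac16Q\rho_1\le|Y(u)|\le4Q\rho_k .
$$
By \eqref{e:vstar}, the integer vector $v=(q,p)=v_*+u$ satisfies
$$
\tfrac12q_*\le q\le\tfrac32q_*,\qquad|\Delta_S(v)|\ll qa_i,\qquad
100Q\rho\le|Y(v)|\le5Q\rho_k .
$$
Hence $\rho<|p'/q-z|\le\ell(S)$. By Lemma~\ref{l:force}, the point
$p'/q$ lies in a marked cube contained in $27S$. This contradicts
\eqref{e:ring}.
\end{proof}

\subsection{The finale}

Each $w\in W$ accounts for a part of $E_t$ of measure
$O((\ve(Q)r)^d)$. On adding \eqref{e:count} over the $2^{i_0}$
intervals, we obtain
$$
|E_t|\ll\psi(2^t)^d+\sum_{l=0}^t(l+1)2^{-cdl}\,(\ve(Q)a_l)^d\,\#\cB(a_l).
$$
The first term is summable over $t$, since $\psi$ is regular. For the
second, define $u$ by $2^{-u}\le a_l<2^{1-u}$. As $r\ge Q^{-3}$, we
have $u\le3t$ and so $\ve(Q)\le\eta_u$. For fixed $l$, different $t$
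give different $u$, because $r$ at least halves when $t$ increases.
Thus (iv) gives $\sum_t|E_t|\ll1+\sum_l(l+1)2^{-cdl}<\infty$. This
proves Theorem~\ref{t3}. \qed

\section{Proof of Theorem \ref{t2}*}\label{s:div}

On replacing $\psi(q)$ by $\min\{\psi(q),q^{-1/n}\}$, we may assume
that $\kappa_t:=2^t\psi(2^t)^n\le1$. We still have
$\sum\kappa_t=\infty$. Put $s_t=(1+\kappa_1+\dots+\kappa_t)^{-1/n}$. By
(F3),
$$
\sum_ts_t^n\kappa_t=\infty\qquad\text{and}\qquad\sum_ts_t^{n+1}\kappa_t<\infty .
$$
The second series bounds $\sum_q\phi_0(q)^n$, where
$\phi_0(q)=\sup\{s_t\psi(2^t):s_t2^t\ge q\}$. Let $\phi\ge\phi_0$ be
the regular function given by Lemma~\ref{l:reg}. By hypothesis,
$\mu(\cS(\phi))=0$.

Suppose that $\cS(\psi,\theta)$ is not full. Then there is a compact
set $E$ of positive measure that satisfies \eqref{e:E} and
\begin{equation}\label{e:avoid}
\|q\ff(x)-\theta\|\ge\psi(q)\qquad\text{for all }x\in E,\ q\ge q_0 .
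\end{equation}
Apply Lemma~\ref{l:mark} with $\eta_u=1$. Fix a small $\epsilon>0$, and
put
$$
Q=2^t,\qquad r=\epsilon\,\psi(Q)/Q,\qquad
\Gamma_t=t^{-2}+\sum_{l=0}^t(2^lr)^d\,\#\cB(a_l).
$$
As at the end of \S\ref{s:conv}, we have $\sum\Gamma_t<\infty$. So
$\Gamma_t=o(s_t^n\kappa_t)$ along some sequence of $t$. Along this
sequence choose powers $R$ of $2$ such that
\begin{equation}\label{e:R}
(R/r)^d\,\Gamma_t\to0\qquad\text{and}\qquad(R/r)^ds_t^n\kappa_t\to\infty .
\end{equation}
For large $t$ we then have $r\le R\le t^2r$, and so $QR\to0$.

For $x\in E$ let $I\ni x$ be the dyadic cube of side $R$. The set of
$x$ such that $27I^{(l)}$ contains a cube of $\cB(a_l)$ for some
$l\le t$ has measure $\ll(R/r)^d\Gamma_t$. So for large $t$ we can fix
$x\in E$ outside this set. The body
$$
\cC=\{v=(q,p):|q|\le Q,\ |p'-qx|\le QR,\ |\Delta_I(v)|\le Qr\}
$$
has volume $2^{n+1}\epsilon^n\kappa_t(R/r)^d$.

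We claim that, for a suitable constant $i_0$, the body
$2^{-i_0}s_t\cC$ contains no non-zero integer point. Such a point has
$q\ne0$, because $QR\to0$. Changing its sign if necessary, we have
$2^{-i-1}s_tQ<q\le2^{-i}s_tQ$ with $i_0\le i\le t$. Since
$s_tQr\le\phi(s_tQ)$, Lemmas~\ref{l:up} and~\ref{l:force} apply with
$s_tQ$ in place of $Q$. They produce a cube of $\cB(a_i)$ in
$27I^{(i)}$, contrary to the choice of $x$.

By (F1) and \eqref{e:R}, it follows that $\cov(\cC)\to0$. So for large
$t$ there is an integer point $(q,p)$ with
$$
(q,p+\theta)\in\tfrac34Q\,(1,x,A_I(x))+\tfrac14\cC .
$$
Then $Q/2\le q\le Q$, and $P=(p+\theta)/q$ satisfies $|P'-x|\le R/2$
and $|P''-A_I(P')|\le r/2$. Lemma~\ref{l:flat} gives $\tilde x\in E$
with $|\ff(\tilde x)-P|\le Cr$, where $C$ does not depend on
$\epsilon$. Thus
$\|q\ff(\tilde x)-\theta\|\le C\epsilon\,\psi(q)$. For
$\epsilon<1/C$ this contradicts \eqref{e:avoid}. The proofs of
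Theorems~\ref{t2}*, \ref{t2}(a) and~\ref{t1} are complete. \qed

\section{Proof of Theorem \ref{t2}(b)}\label{s:ex}

Now \eqref{e:series} diverges, so $d\le2$. We construct
$f:[0,1)^d\to\R^m$ and $\theta$ at random, and take $\cM$ to be the
graph of $f$ over $(0,1)^d$. The graph is made of small bumps. The
bumps above two typical points are almost independent and uniformly
distributed, and this is enough for Khintchine's theorem. However, they
are correlated with $\theta$, so that a fixed proportion of them carry
the graph very close to a point $(p+\theta)/q$.

\subsection{The parameters}

Put
$$
B=10(n+1),\qquad T_j=(B+1)^j,\qquad H_j=2^{T_j},
$$
so that $H_{j+1}=H_j^{B+1}$.

\begin{lemma}\label{l:b}
There are numbers $b_j\in\{0\}\cup[T_j^{-1},1]$ such that
\begin{equation}\label{e:b}
\sum_jb_j\min\{1,H_{j+1}\rho\}\ll\omega(\rho)\qquad(0<\rho\le1),
\end{equation}
and such that $\gamma_j\le1$ and $\sum\gamma_j=\infty$, where
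$\gamma_j=b_j\sqrt{T_j}$ if $d=1$ and $\gamma_j=b_j^2\log T_j$ if
$d=2$.
\end{lemma}

\begin{proof}
Let $\beta_j=\omega(1/H_{j+1})$. The divergence of \eqref{e:series}
gives $\sum\beta_j^dT_j^{1-d/2}=\infty$. Group the indices according to
the value of $\lfloor\log_2\beta_j\rfloor$. Put $b_j=\beta_j$ for the
last index of each group, and $b_j=0$ otherwise. A group with last
index $j$ contributes $O(\gamma_j)$ to the above series, so
$\sum\gamma_j=\infty$. This remains true when every $b_j<1/T_j$ is
replaced by $0$.

By monotonicity and concavity, each term in \eqref{e:b} is at most
$\omega(\rho)$. The non-zero terms grow at least geometrically while
$H_{j+1}\rho<1$, and decay geometrically afterwards. This proves
\eqref{e:b}. Finally, if $\gamma_j>1$, decrease $b_j$ until
$\gamma_j=1$.
\end{proof}

Choose powers $s_j\le\frac18$ of $2$ with
$s_j\asymp(1+\gamma_1+\dots+\gamma_j)^{-1/2}$. By (F3),
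\begin{equation}\label{e:s}
\sum s_j^2\gamma_j=\infty,\qquad\sum s_j^3\gamma_j<\infty,\qquad s_j\gg j^{-1/2}.
\end{equation}

The construction has stages $j\ge j_0$. It involves large constants
$C_0,C_1$, which are fixed in Lemma~\ref{l:success}, and $j_0$ is
chosen last. Within a stage we drop the index $j$. If $b>0$, put
$$
\begin{array}{llll}
N=\lfloor s^2T/(n+1)\rfloor,&\lambda=1/8,&\Lambda=1&\quad\text{if }d=1,\\[.5ex]
N=\lfloor\sqrt T\rfloor,&\lambda=T^{-1/8},&\Lambda=L&\quad\text{if }d=2,
\end{array}
$$
where in both cases $L$ is the least power of $2$ exceeding
$C_0b^{-1}(N/\log\frac1\lambda)^{1/2}$. Let $\tau=(s/\Lambda)^{n+1}$.
Then $L\lambda b\to\infty$ with $j$, and
\begin{equation}\label{e:par}
L\le T^2,\qquad\tau\le\lambda^2,\qquad\tau^N\ge1/H,\qquad N(s/L)^d\asymp s^2\gamma .
\end{equation}
For $1\le k\le N$ define $r_k,R_k,Q_k$ by
$$
r_k=H^{-B}\tau^k,\qquad R_k=Lr_k,\qquad Q_k^{n+1}R_k^dr_k^m=C_1 .
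$$
Since $Q_kr_k=(C_1L^{-d}r_k)^{1/(n+1)}$ and
$H^{-B-1}\le r_k\le H^{-B}$, we have
\begin{equation}\label{e:Q}
H^{-11}\le sQ_kr_k\le Q_kR_k\le H^{-9},\qquad Q_k\ge H^{10n-1},\qquad
\Lambda Q_{k+1}r_{k+1}=sQ_kr_k .
\end{equation}

\subsection{The graph}

Stage $j$ adds to $\theta$ a vector $\sigma$ that is uniform in
$[0,1/H]^n$. It adds to $f$ a map $\zeta+g$. We write $f_{<j}$ and
$\theta_{\le j}$ for the partial sums. Each new random variable is
independent of those before it, unless its definition says otherwise.

Fix a smooth compactly supported $\chi:\R^d\to[0,1]$ that equals $1$ on
$[0,1]^d$. Put
$$
\zeta(x)=H^{-3}\sum_{z\in\Z^d}\xi_z\,\chi(Hx-z),
$$
where the $\xi_z$ are uniform in $[-1,1]^m$. Then
$|D^l\zeta|\ll H^{l-3}$ for $l\le2$. The density of $\zeta(x)$ is
$\ll H^{3m}$ everywhere, and $\gg H^{3m}$ within $\frac12H^{-3}$ of the
origin. Also $\zeta(x)$ and $\zeta(\tilde x)$ are independent unless
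$|x-\tilde x|\ll1/H$.

If $b=0$, put $g=0$. Otherwise take a smooth $\varphi:\R^d\to[0,1]$
that equals $1$ for $|x|\le\lambda$, vanishes for $|x|\ge\frac15$, and
satisfies
$$
|D\varphi|\ll\lambda^{-1},\qquad|D^2\varphi|\ll\lambda^{-2},\qquad
\int|D\varphi|^2\ll\frac1{\log(1/\lambda)} .
$$
For $d=1$ this is a fixed function. For $d=2$ it is the usual
logarithmic cut-off, namely a fixed smooth function of
$\log(x_1^2+x_2^2)/\log\lambda$.

A \emph{$k$-cube} is a dyadic subcube $I$ of $[0,1)^d$ of side $R_k$.
Let $x_I$ be its centre. Each $k$-cube will receive a \emph{label}
$$
U_I=(U_I',U_I'')\in\Pi:=[-\tfrac14,\tfrac14]^d\times[-1,1]^m .
$$
Starting from $g_0=0$, call a $k$-cube \emph{active} if
$|Dg_{k-1}|\le b$ on it, and put
$$
g_k(x)=g_{k-1}(x)+\sum_{I\text{ an active $k$-cube}}
r_kU_I''\,\varphi\Big(\frac{x-x_I}{R_k}-U_I'\Big),\qquad g=g_N .
$$
Each bump is supported inside its own cube. Hence the restriction of
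$g_k$ to a $k$-cube depends only on the labels of the cubes containing
it. Whatever the labels are,
$$
|g|\le H^{-B},\qquad|Dg_k|\le2b,\qquad
|D^2g_k|\ll(\lambda^2L^2r_k)^{-1}\le bH_{j+1}.
$$
By \eqref{e:b}, the map $f$ is of class $C^{1,\omega}$, and all its
partial sums are uniformly Lipschitz. Since $\tau\le\lambda^2$ and
$|D^2f_{<j}|\ll H$, we also have
\begin{equation}\label{e:F}
R_k^2\,|D^2F_{k-1}|\ll r_k,\qquad\text{where }F_k:=f_{<j}+\zeta+g_k .
\end{equation}
The constant here does not depend on $C_0$ or $C_1$.

\subsection{The labels}

We first give each $1$-cube $K$ a shift of its own. Choose $x^*_K\in K$,
$J_K\in\{1,\dots,H^{10n-2}\}$ and $\nu_K\in[0,H^{-11}]^n$ uniformly,
and put
$$
y_K=(x_K^*,F_0(x_K^*)),\qquad
\theta_K=\theta_{\le j}+J_Ky_K+\nu_K\ \in\ \T^n=\R^n/\Z^n .
$$
Near $y_K$, replacing $\theta$ by $\theta_K$ amounts to shifting the
denominators by $J_K$. Nevertheless the shifts of two different cubes
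are nearly independent. From now on $x$ and $\tilde x$ denote, in
probabilistic statements, uniform points of $[0,1)^d$ that are
independent of each other and of the construction. Distances between
laws are in total variation.

\begin{lemma}\label{l:shift}
Fix the stages before $j$, and let $K\ni x$ and $\tilde K\ni\tilde x$
be $1$-cubes. The law of
$(x,\tilde x,\zeta,\theta_K,\theta_{\tilde K})$ changes by $O(1/H)$ if
$(\theta_K,\theta_{\tilde K})$ is replaced by an independent uniform
point of $\T^{2n}$.
\end{lemma}

\begin{proof}
Discard the events $K=\tilde K$ and $|x_K^*-x_{\tilde K}^*|\ll1/H$,
which have probability $O(1/H)$. On the remaining event,
$(y_K,y_{\tilde K})$ has density $\ll H^{6m}$ on $\T^{2n}$. Condition
on $x,\tilde x,\zeta,y_K,y_{\tilde K}$. The Fourier coefficient of the
law of $(\theta_K,\theta_{\tilde K})$ at $(a,\tilde a)\in\Z^{2n}$ has
modulus
$$
\big|\hat\sigma(a+\tilde a)\,\hat\nu(a)\,\hat\nu(\tilde a)\,
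\Phi(a\cdot y_K)\,\Phi(\tilde a\cdot y_{\tilde K})\big|,
$$
where $\hat\sigma$, $\hat\nu$ and $\Phi$ are the Fourier transforms of
the laws of $\sigma$, $\nu_K$ and $J_K$. By Parseval's identity,
$$
\sum_a|\hat\sigma(a)|^2=H^n,\qquad\sum_a|\hat\nu(a)|^2=H^{11n},\qquad
\int_{\T^n}|\Phi(a\cdot y)|^2dy=H^{2-10n}\quad(a\ne0).
$$
So the sum of the squared coefficients over $(a,\tilde a)\ne0$ has
expectation
$$
\ll H^{6m}\big(H^{12n}H^{4-20n}+H^nH^{2-10n}\big)\ll H^{-2}.
$$
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

Now fix a $1$-cube $K$. Choose $\vartheta_1,\dots,\vartheta_N$ with
$\vartheta_k$ uniform in $\Lambda Q_kr_k[-1,1]^n$, and put
$\theta_{K,k}=\theta_K-\vartheta_{k+1}-\dots-\vartheta_N$. By
\eqref{e:Q},
\begin{equation}\label{e:thk}
\theta_{K,k}=\theta_{K,k-1}+\vartheta_k,\qquad
\|\theta_{K,k}-\theta_K\|\le2sQ_kr_k .
\end{equation}
We label the $k$-cubes $I\subset K$ for $k=1,\dots,N$ in turn. Write
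$F,Q,R,r$ for $F_{k-1},Q_k,R_k,r_k$, and let
$$
\cC_I=\big\{(q,p):|q|\le Q,\ |p'-qx_I|\le QR,\
|p''-qF(x_I)-DF(x_I)(p'-qx_I)|\le Qr\big\}.
$$
This body has volume $2^{n+1}C_1$. Call $I$ \emph{good} if it is active
and $\cov(\cC_I)\le\epsilon_0$, where $\epsilon_0\le\frac18$ is small
in terms of the constant in \eqref{e:F}. If $I$ is not good, choose
$U_I$ uniformly.

Suppose that $I$ is good. The translate of $\epsilon_0\cC_I$ centred at
$\frac32Q(1,x_I,F(x_I))$ contains a point $(q,p+\theta_{K,k})$ with
$(q,p)\in\Z^{n+1}$. So there is a point $P=(p+\theta_{K,k})/q$ with
\begin{equation}\label{e:Ppt}
Q\le q\le2Q,\qquad|P'-x_I|\le R/8,\qquad|P''-F(P')|\le r .
\end{equation}
Select one by a fixed measurable rule. With $\upsilon$ uniform in
$[-1,1]^d$, put
$$
V=\Big(\frac{P'-x_I}R+\lambda\upsilon,\ \frac{P''-F(P')}r\Big)\in\Pi .
$$
If $U_I=V$, then the graph of $F_k$ passes through $P$.

\begin{lemma}\label{l:dens}
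Fix $F$ and the value of $\theta_{K,k-1}$, and regard $V$ as a function
of independent uniform $\vartheta_k$ and $\upsilon$. Then $V$ has a
density $\varrho\le C_2$ with respect to the uniform law on $\Pi$,
where $C_2\ge2$ is a constant.
\end{lemma}

\begin{proof}
The body $\cC_I$ contains a fundamental domain of $\Z^{n+1}$. So if
$\cC\supset\cC_I$ is a symmetric convex body, every translate of $\cC$
contains $O(\vol\cC)$ integer points. We bound the density by summing
over those $(q,p)$ that satisfy \eqref{e:Ppt} for some value of
$\vartheta_k$.

If $d=1$, these lie in a translate of $O(1)\cC_I$, so there are
$O(C_1)$ of them. For each, $P$ is uniform in a cube of side $\asymp r$.
Hence $V''$ has bounded density. Given $P$, so has $V'$, because
$\lambda=\frac18$.

If $d=2$, they lie in a translate of the body
$|q|\le2Q$, $|p-q(x_I,F(x_I))|\ll QR$. So there are $O(Q^{n+1}R^n)$ of
them. For each, $P$ has density $\ll R^{-n}$, and hence $V$ has density
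$\ll R^{-n}R^dr^m$. The total is again $O(C_1)$.
\end{proof}

With probability $1/C_2$, declare the good cube $I$ \emph{successful}
and put $U_I=V$. Otherwise draw $U_I$ with density
$(C_2-\varrho)/(C_2-1)$. This completes the construction.

Suppose for a moment that $\theta_K$ were uniform and independent of
$\zeta$. Then $\zeta,\theta_{K,0},\vartheta_1,\dots,\vartheta_N$ would
be independent. In particular, $\vartheta_k$ would be independent of
$\zeta$, $\theta_{K,k-1}$ and the earlier labels in $K$. Given these,
the label of a good cube would have density
$\varrho/C_2+(C_2-\varrho)/C_2=1$. Therefore:
\begin{equation}\label{e:ideal}
\begin{array}{l}
\text{for such a $\theta_K$, the labels of the cubes containing a given point of $K$}\\
\text{are uniform, and are independent of each other and of $\zeta$.}
\end{array}
\end{equation}

\subsection{The homogeneous case}

\begin{lemma}\label{l:conc}
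For each $j$ there is a probability measure $\fm_j$ on
$[0,1)^d\times\R^m$, determined by the earlier stages, such that for
every Borel set $A\subset\R^n$
$$
\mathbb E\big(|\ff^{-1}(A)|-\fm_j(A)\big)^2\ll1/H .
$$
The density of $\fm_j$ at $(x,z)$ is $\ll H^{3m}$. It vanishes unless
$|z-f_{<j}(x)|\ll H^{-3}$, and it is $\gg H^{3m}$ if
$|z-f_{<j}(x)|\le\frac14H^{-3}$.
\end{lemma}

\begin{proof}
Fix the stages before $j$. For $i\ge j$, let $\Xi_i$ consist of the map
$\zeta$ of stage $i$ and the two lists of labels, at that stage, of the
cubes containing $x$ and $\tilde x$. Let $\pi_i$ be the law of $\Xi_i$
under which all these labels are uniform and independent of each other
and of $\zeta$. By Lemma~\ref{l:shift} and \eqref{e:ideal}, the joint
law of $x$, $\tilde x$, the stages before $i$ and $\Xi_i$ changes by
$O(1/H_i)$ if $\Xi_i$ is replaced by an independent sample of $\pi_i$.
By induction on $i$, the law of $(x,\tilde x,\Xi_j,\Xi_{j+1},\dots)$ is
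within $O(1/H_j)$ of the product law.

These data determine $\ff(x)$ and $\ff(\tilde x)$. Let $\fm_j$ be the
law of $\ff(x)$ under the product law. There $f(x)$ is the sum of
$f_{<j}(x)$, of $\zeta(x)$, and of a term of size $O(H^{-B})$ that is
independent of $\zeta(x)$ given $x$. This gives the density bounds.
Under the product law $f(x)$ and $f(\tilde x)$ are independent given
$x,\tilde x$, unless $|x-\tilde x|\ll1/H$. So the true law of
$(\ff(x),\ff(\tilde x))$ is within $O(1/H)$ of $\fm_j\otimes\fm_j$. It
remains to note that the expectation in the lemma equals
$\mathbb E\big[(1_A(\ff(x))-\fm_j(A))(1_A(\ff(\tilde x))-\fm_j(A))\big]$.
\end{proof}

\begin{lemma}\label{l:Kh}
Almost surely, $\cM$ is of Khintchine type.
\end{lemma}

\begin{proof}
Assign $t$ to stage $j$ if $6nT_j\le t<6nT_{j+1}$. Put $Q=2^t$, and let
$\delta$ be a power of $2$ such that $\kappa:=Q\delta^n$ lies in
$[t^{-2},1]$. Let $A_t(\delta)$ be the set of $y$ with $\|qy\|<\delta$
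for some $q\in[Q,2Q)$. For a small constant $\epsilon_1$, take a
maximal $Q^{-1-1/n}$-separated set of rational points $p/q$ with
$\epsilon_1Q\le q\le Q$. Let $A_t^*(\delta)$ be the union of the open
balls of radius $\delta/Q$ about them.

Consider a cube in $\R^n$ of side
$\varsigma\asymp H^{-3}\ge Q^{-1/(2n)}$. By Dirichlet's theorem it is
covered by the closed balls of radius $q^{-1}Q^{-1/n}$ about the $p/q$
with $q\le Q$. Those with $q<\epsilon_1Q$ cover measure
$\ll\epsilon_1\varsigma^n+1/Q$. So the cube contains
$\asymp\varsigma^nQ^{n+1}$ of our separated points. Hence the relative
measures in the cube of
$$
A_t(\delta),\qquad A_t^*(\delta),\qquad
A_t^*(\delta)\cap A_{\tilde t}^*(\tilde\delta)
\quad(\tilde t>t,\ \tilde\delta\le\delta)
$$
are respectively
\begin{equation}\label{e:rel}
\ll\kappa,\qquad\asymp\kappa,\qquad\ll\kappa\,(\tilde\kappa+2^{t-\tilde t}).
\end{equation}
For the last bound, note that a ball of radius $\delta/Q$ meets
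$O(1+(\delta/Q)^n\tilde Q^{n+1})$ of the balls of
$A^*_{\tilde t}(\tilde\delta)$.

Divide $[0,1)^d$ into dyadic cubes $I$ of side
$\ell_j\asymp H^{-1/10}$. By the density bounds in Lemma~\ref{l:conc},
\eqref{e:rel} also holds for the relative $\fm_j$-measures in
$I\times\R^m$. For $t,\tilde t$ in stage $j$ this concerns
$O(T^4H^{1/5})$ sets $A\subset I\times\R^m$. By Chebyshev's inequality
and the Borel--Cantelli lemma, almost surely
$\big||\ff^{-1}(A)|-\fm_j(A)\big|\le H^{-1/3}$ for all of them, once
$j$ is large. This error is $o(|I|T^{-4})$. So almost surely, for large
$j$, \eqref{e:rel} holds for the relative measures in every $I$ of the
preimages under $\ff$. Fix such an $f$, and let $\psi$ be any
approximating function.

If $\sum\psi(q)^n<\infty$, then for large $t$ we can choose admissible
$\delta_t\ge\psi(2^t)$ with $\sum\kappa_t<\infty$. Hence
$\mu(\cS(\psi))=0$.

If $\sum\psi(q)^n=\infty$, let $\delta_t$ be the largest power of $2$
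not exceeding $\min\{\frac12\psi(2^t),2^{-t/n}\}$, and discard those
$t$ with $\kappa_t<t^{-2}$. Over the remaining $t$ of stage $j$, let
$\Sigma_j$ be the sum of the $\kappa_t$, and let $G_j$ be the union of
the sets $\ff^{-1}(A_t^*(\delta_t))$. Then $\sum\Sigma_j=\infty$. By
\eqref{e:rel} and the Cauchy--Schwarz inequality,
$|G_j\cap I|\gg\min\{1,\Sigma_j\}|I|$.

Let $E$ be the set of $x$ with $\|q\ff(x)\|\ge\psi(q)$ for all
$q\ge q_0$, and let $E_j$ be the union of the cubes of side $\ell_j$
that meet $E$. For large $j$ the distance from $G_j$ to $E$ is
$\gg H_{j+1}^{-12n}$, which is much larger than $\ell_{j+3}$. So $G_j$
misses $E_{j+3}$, and
$$
|E_j|-|E_{j+3}|\gg\min\{1,\Sigma_j\}\,|E| .
$$
Summing over $j$ gives $|E|=0$. Hence $\cS(\psi)$ is $\mu$-full.
\end{proof}

\subsection{The inhomogeneous case}

\begin{lemma}\label{l:success}
If $C_0$ and $C_1$ are large, then the $k$-cube $I$ containing $x$ is
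successful with probability at least $1/(3C_2)$.
\end{lemma}

\begin{proof}
Fix the earlier stages. By Lemma~\ref{l:shift}, it suffices to show
that $I$ is good with probability at least $\frac12$ when $\theta_K$ is
uniform and independent of $x$ and $\zeta$. Then \eqref{e:ideal}
applies.

Since the $U''$ are symmetric, the increments
$Dg_l(x)-Dg_{l-1}(x)$ are orthogonal. Each has mean square
$\ll L^{-2}\int|D\varphi|^2$. So
$\mathbb E|Dg_{k-1}(x)|^2\ll b^2/C_0^2$. Moreover $Dg_{k-1}$ varies by
$O(1/L)=o(b)$ on $I$. Hence $I$ is active with probability at least
$\frac34$ if $C_0$ is large.

Suppose that $\cov(\cC_I)>\epsilon_0$. By (F2), some non-zero integer
form $a_0q+a\cdot p$ is $O(1)$ on $\cC_I$. Let $G=D(F-\zeta)(x)$. By
\eqref{e:F} and the bound $|D\zeta|\le1/L$, the body $O(1)\cC_I$
contains the vectors
$$
Q(1,x,F(x)),\qquad QR\,(0,e',Ge'),\qquad Qr\,(0,0,e'')
\qquad(|e'|,|e''|\le1).
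$$
It follows that $a\ne0$ and
$$
\|a\cdot(x,F(x))\|\ll1/Q,\qquad|a'+G^{\mathsf T}a''|\ll1/(QR),\qquad
|a''|\ll1/(Qr).
$$
For each $a''$ the second inequality allows $O((QR)^{-d})$ vectors
$a'$, and these do not depend on $\zeta$. If $a''=0$, the first
inequality has probability $\ll1/Q$ over $x$. If $a''\ne0$, it has
probability $\ll Q^{-1}(1+H^3/|a''|)$ over $\zeta$, given $x$ and the
labels. By \eqref{e:Q}, the total probability is
$$
\ll Q^{-1}(QR)^{-d}\big((Qr)^{-m}+H^{3m+3}\big)\ll1/C_1 .
$$
This is at most $\frac14$ if $C_1$ is large.
\end{proof}

Let $X_{j,k}\subset[0,1)^d$ be the union, over the successful $k$-cubes
of stage $j$, of the balls of radius $sr_k$ about the points $P'$. Take
a point $x$ in one of these balls, and let $K$ be its $1$-cube. The
graph of $F_k$ passes through $P$, and $|f-F_k|\ll sr_k$. So
$|\ff(x)-P|\ll sr_k$, and \eqref{e:thk} gives
$\|q\ff(x)-\theta_K\|\ll sQ_kr_k$. Furthermore
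$|\ff(x)-y_K|\ll H^{1-B}$, and therefore
$\|\theta_K-\theta-J_K\ff(x)\|\ll H^{-11}$. By \eqref{e:Q}, there is a
constant $C_3$ such that
$$
\|(q-J_K)\ff(x)-\theta\|<C_3\,sQ_kr_k,\qquad\tfrac12Q_k\le q-J_K\le2Q_k .
$$
Let $\psi(q)$ be the supremum of $C_3sQ_kr_k$ over all $(j,k)$ with
$2Q_k\ge q$. This is an approximating function, and $\ff$ maps
$\limsup X_{j,k}$ into $\cS(\psi,\theta)$. By \eqref{e:s} and
\eqref{e:par},
$$
\sum_q\psi(q)^n\ll\sum_{j,k}Q_k(sQ_kr_k)^n\ll\sum_jNs^nL^{-d}
\ll\sum_js_j^3\gamma_j<\infty .
$$

Finally, list the sets $X_{j,k}$ in order as $X_1,X_2,\dots$, and let
$\alpha_i$ be the value of $(s/L)^d$ for $X_i$. By \eqref{e:s} and
\eqref{e:par} we have $\sum\alpha_i=\infty$. By Lemma~\ref{l:success}
we have $\mathbb E|X_i|\asymp\alpha_i$. Each $X_i$ has at most one ball
in each of its cubes, and the radii at least halve from one set to the
next. Hence
$$
|X_i\cap X_l|\ll\alpha_i(\alpha_l+2^{i-l})\qquad(i\le l).
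$$
The Kochen--Stone lemma \cite{KS} states that events $\mathcal X_i$
with $\sum\mathbb P(\mathcal X_i)=\infty$ satisfy
$$
\mathbb P(\limsup\mathcal X_i)\ge\limsup_{M\to\infty}
\frac{\big(\sum_{i\le M}\mathbb P(\mathcal X_i)\big)^2}
{\sum_{i,l\le M}\mathbb P(\mathcal X_i\cap\mathcal X_l)} .
$$
Applied to the events $x\in X_i$, it gives
$\mathbb E\,|\limsup X_i|>0$. So $\mu(\cS(\psi,\theta))>0$ with
positive probability. Together with Lemma~\ref{l:Kh}, this proves
Theorem~\ref{t2}(b). \qed

\end{document}
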